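# Prescribed σₖ curvature for every k: the Dirichlet problem in Minkowski space and global curvature estimates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Dirichlet problem for spacelike graphs of prescribed $\sigma_k$ curvature over uniformly convex domains in Minkowski space, for all $2\le k\le n$, under a necessary and sufficient condition on the boundary data. We also prove the global curvature estimate for closed star-shaped $k$-convex hypersurfaces of $\mathbb R^{n+1}$ with $\sigma_k=f(X,\nu)$, for all $k$. Both results follow from a modulus of continuity for the normal. Away from the boundary, this uses only positive upper and lower bounds for $\sigma_k$.

## 1. Introduction

Throughout, $2\le k\le n$ and $\Gamma_k=\{\lambda\in\mathbb R^n:\sigma_1,\dots,\sigma_k>0\}$. A hypersurface is *admissible* if its principal curvatures $\kappa$ lie in $\Gamma_k$ everywhere. For $\varepsilon\in\{-1,0,1\}$ and a function $u$ with $1+\varepsilon|Du|^2>0$, put
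$$W=\sqrt{1+\varepsilon|Du|^2},\qquad g=I+\varepsilon\,Du\otimes Du,\qquad h=D^2u/W .$$
Let $\kappa[u]$ denote the eigenvalues of $h$ with respect to $g$, and call $u$ admissible if $\kappa[u]\in\Gamma_k$. The case $\varepsilon=-1$ describes spacelike graphs in Minkowski space, $\varepsilon=1$ Euclidean graphs, and $\varepsilon=0$ the Hessian. The letter $\ell$ denotes a gradient bound, **with $\ell<1$ if $\varepsilon=-1$**.

### Known results

*Minkowski space.* The Dirichlet problem for $\sigma_k(\kappa[u])=\psi$ was solved for $k=1$ by Bartnik–Simon [BS], for $k=n$ by Delanoë [De], and for $k=2$ by Bayard [Ba] and Urbas [Ur]. The methods of Ren–Wang [RW1, RW2] apply to $k=n-1$ and $k=n-2$. Guo and Jiao [GJ] record the range $3\le k\le n-3$ as an open problem.

*Euclidean space.* Guan, Li and Li [GLL, Remark 3.5] asked whether a $C^1$ bound implies a curvature bound for closed admissible solutions of $\sigma_k(\kappa)=f(X,\nu)$. Guan–Ren–Wang [GRW] proved this for convex hypersurfaces, and for star-shaped ones when $k=2$. Ren–Wang [RW1, RW2] treated $k=n-1,n-2$. The best results we know are those of Yan [Ya] for $k\ge n/2$ and, independently, Yang [Yg] for $k>n/2$. They leave open $3\le k<n/2$.

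### New results

Let $\Omega\subset\mathbb R^n$ be a smooth, bounded, uniformly convex domain.

**Theorem 1.** *Let $\varepsilon=-1$ and $\varphi\in C^\infty(\partial\Omega)$. Let $\psi(x,z)\in C^\infty(\overline\Omega\times\mathbb R)$ satisfy $\psi>0$ and $\psi_z\ge0$. The problem*
$$\sigma_k(\kappa[u])=\psi(x,u)\ \text{ in }\Omega,\qquad u=\varphi\ \text{ on }\partial\Omega$$
*has a spacelike admissible solution $u\in C^\infty(\overline\Omega)$ if and only if $\varphi$ extends to a spacelike admissible function in $C^\infty(\overline\Omega)$. The solution is unique.*

No subsolution is assumed. The theorem applies to all data with a smooth convex spacelike extension, such as spacelike affine data: add a small multiple of a uniformly convex defining function of $\Omega$.

**Theorem 2.** *Let $\Sigma\subset\mathbb R^{n+1}$ be a smooth, closed, star-shaped, admissible hypersurface with $|X|\le\Lambda$ and $X\cdot\nu\ge1/\Lambda$. Suppose $\sigma_k(\kappa)=f(X,\nu)$, where $f$ is positive and $C^2$ on $\{|X|\le\Lambda\}\times S^n$. Then $|\kappa|\le C(n,k,\Lambda,\inf f,\|f\|_{C^2})$.*

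**Theorem 3.** *Let $\varepsilon\in\{-1,0,1\}$. Let $u\in C^\infty(\overline\Omega)$ be admissible, with $|Du|\le\ell$, $u=\varphi$ on $\partial\Omega$, and $\sigma_k(\kappa[u])=f(x,u,Du)$, where $f$ is positive and $C^2$. Then $|D^2u|\le C$. The constant depends only on $n,k,\ell,\Omega,\varphi$, and on $\inf f$ and $\|f\|_{C^2}$ over the a priori bounded range of $(x,u,Du)$.*

The main new ingredient is the following theorem, together with its version for graphs (Proposition 5.3). It is a $\sigma_k$ analogue of the $C^1$ part of Caffarelli's regularity theory for the Monge–Ampère equation [Ca].

**Theorem 4.** *The unit normals of all smooth, closed, star-shaped, admissible hypersurfaces of $\mathbb R^{n+1}$ with*
$$|X|\le\Lambda,\qquad X\cdot\nu\ge1/\Lambda,\qquad 1/\Lambda\le\sigma_k(\kappa)\le\Lambda$$
*have a common modulus of continuity.*

### Method

Our use of comparison functions resembles Qiao's idea of a *pseudo-solution* [Q]: for $\sigma_k$ equations, an admissible function can serve as a comparison function whatever the right-hand side, with no subsolution inequality. Qiao used it for Hessian equations on closed manifolds with $k\in\{2,n-1,n\}$.

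We make a comparison at every scale. Mean curvature flow for time $r^2$ turns the solution into an admissible comparison hypersurface at distance $O(r)$. Where this distance is largest, the comparison hypersurface has bounded $\sigma_k$. If the distance is not $o(r)$, a blow-up of the solution at an extremal scale is a nonflat convex cone, and the lower bound on $\sigma_k$ excludes such a cone. Once the normal is equicontinuous, the curvature estimate needs only the ordinary concavity of $\sigma_k^{1/k}$.

Global estimates for Hessian equations with Hölder continuous right-hand side were recently obtained in [Ly, JLZ], and [JLZ] also uses an auxiliary flow. In our problems no continuity of $f(X,\nu(X))$ is known in advance.

## 2. Preliminaries

The letters $c,C$ denote positive constants depending only on the data.

### Algebra

We also write $\Gamma_k$ for the corresponding cone of symmetric matrices. We write $(\lambda|i)$ for $\lambda$ with its $i$-th entry removed. The following facts are classical [CNS, CW, Li].

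- $\Gamma_k$ is an open convex cone and a component of $\{\sigma_k>0\}$. If $M\in\Gamma_k$ and $M'\in\overline\Gamma_k$, for instance $M'\ge0$, then $M+M'\in\Gamma_k$ and $\sigma_k(M+M')\ge\sigma_k(M)$.
- If $M\in\Gamma_k$, then $|M|\le\operatorname{tr}M$, and the compression of $M$ to any hyperplane lies in $\Gamma_{k-1}$.
- $(\sigma_k/\sigma_m)^{1/(k-m)}$ is concave on $\Gamma_k$ for $0\le m<k$.
- $F=\partial\sigma_k/\partial M$ is positive definite on $\Gamma_k$, with trace $(n-k+1)\sigma_{k-1}$. Gårding's inequality $\operatorname{tr}(FM')\ge k\sigma_k(M)^{1-1/k}\sigma_k(M')^{1/k}$ holds for $M'\in\Gamma_k$.
- If $\lambda_1$ is the largest eigenvalue, then $F^{11}\lambda_1\ge\frac kn\sigma_k$.

At $M=\operatorname{diag}\lambda$ we have $F^{ii}=\sigma_{k-1}(\lambda|i)$ and
$$\sigma_k''(\xi,\xi)=\sum_{i\ne j}\sigma_{k-2}(\lambda|ij)(\xi_{ii}\xi_{jj}-\xi_{ij}^2),\qquad F^{ii}-F^{jj}=(\lambda_j-\lambda_i)\sigma_{k-2}(\lambda|ij).\tag{2.1}$$

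Define the *margin* $\mu_m(M)=\max\{s:M-sI\in\overline\Gamma_m\}$. By duality, $\mu_m(M)=\min_\Theta\operatorname{tr}(\Theta M)$, where $\Theta$ ranges over the trace-one elements of the dual cone of $\Gamma_m$. These are positive semidefinite. In particular $\mu_m$ is concave.

**Lemma 2.1.**

(a) *If $M\in\Gamma_k$, $|e|=1$ and $M(e,e)\le-b<0$, then $M+b(e\otimes e-I/n)\in\Gamma_k$.*

(b) *If $\lambda\in\partial\Gamma_k$ has a negative entry, then $(\lambda|i)\in\Gamma_{k-1}$ for all $i$.*

(c) *Let $\lambda\in\Gamma_k$, fix $r$, and put $Q_r=\sum_{j\ne r}F^{jj}\lambda_j^2$. Then $F^{ii}|\lambda_i|\le\sigma_k+(nF^{ii}Q_r)^{1/2}$ for all $i$.*

*Proof.* (a) Let $M_s=M+s(e\otimes e-I/n)$ for $0\le s\le b$, so that $M_s(e,e)\le0$. Diagonalize its compression $M'$ to $e^\perp$. As long as $M_s\in\Gamma_k$,
$$\sigma_{k-1}(M_s)=\sigma_{k-1}(M')+M_s(e,e)\sigma_{k-2}(M')-\sum_\alpha\sigma_{k-3}(M'|\alpha)M_s(e,e_\alpha)^2\le\sigma_{k-1}(M')=F(e,e).$$
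Hence $\frac d{ds}\sigma_k(M_s)=F(e,e)-\frac1n\operatorname{tr}F\ge0$, and $M_s$ cannot leave $\Gamma_k$.

(b) We have $(\lambda|i)\in\overline\Gamma_{k-1}$. If it is a boundary point, then $\sigma_{k-1}(\lambda|i)=0$, and so also $\sigma_k(\lambda|i)=0$. A real-rooted polynomial with nonzero constant term has no two consecutive zero coefficients below its degree. Thus $(\lambda|i)$ has at most $k-2$ nonzero entries. Then $\sigma_j(\lambda)\ge0$ for every $j$, which forces $\lambda\ge0$.

(c) Only $i=r$ needs proof. Put $S_j=\sigma_j(\lambda|r)$, so that $F^{rr}=S_{k-1}$ and $F^{rr}\lambda_r=\sigma_k-S_k$. If $k=n$, then $S_k=0$. Otherwise write
$$Q_r=S_1S_k-(k+1)S_{k+1}+\lambda_r(S_1S_{k-1}-kS_k).$$
The last bracket equals $\sum_{j\ne r}\sigma_{k-2}(\lambda|rj)\lambda_j^2\ge0$, and $\lambda_r>-S_k/S_{k-1}$. With Newton's inequality this gives
$$Q_r\ge \frac{kS_k^2}{S_{k-1}}-(k+1)S_{k+1}\ge\frac k{n-k}\,\frac{S_k^2}{S_{k-1}}.\qquad\square$$

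### Geometry

Let $\nabla$ be the connection of $g$. We compute in an orthonormal frame $e_i$ that diagonalizes $h$, with $\kappa_1\ge\dots\ge\kappa_n$. Put
$$H=\operatorname{tr}h,\qquad L=\sum F^{ii}\nabla_{ii},\qquad \mathcal F=\sum F^{ii},\qquad Q=\sum F^{ii}\kappa_i^2 .$$
If $\sigma_k\ge c$, then $\mathcal F\ge c$ and $Q\ge c\kappa_1$. The tensor $h_{ijl}$ is symmetric, and
$$h_{11ii}-h_{ii11}=\varepsilon\kappa_1\kappa_i(\kappa_1-\kappa_i).\tag{2.2}$$

For a graph $X=(x,u)$, the Christoffel symbols are $\varepsilon h_{ij}u_l/W$. Let $\omega=1/W$, and let $E_i=Wg(e_i,\cdot)$, regarded as a vector of $\mathbb R^n$. Direct differentiation gives $\nabla^2X=\omega h\,(-\varepsilon Du,1)$ and
$$\nabla_i\omega=-\varepsilon\kappa_i\nabla_iu,\qquad \nabla_{ii}\omega=-\varepsilon\Big(\sum_lh_{iil}\nabla_lu+\omega\kappa_i^2\Big),\tag{2.3}$$
$$\nabla_iDu=\kappa_iE_i,\qquad \nabla_{ii}Du=\sum_lh_{iil}E_l-2(\nabla_i\log\omega)\nabla_iDu.\tag{2.4}$$
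For a function $b$ of the position, on a graph with $|Du|\le\ell$ or on a Euclidean hypersurface,
$$Lb=\sum F^{ii}D^2b(e_i,e_i)+O(\sigma_k|Db|).\tag{2.5}$$

### The flow

We use graphical mean curvature flow, which is the heat equation if $\varepsilon=0$:
$$v_t=g^{ij}(Dv)v_{ij}=WH.\tag{2.6}$$
It is uniformly parabolic for $|Dv|\le\ell$. The following facts are standard [Li, EH].

**(F1)** A solution with $|Dv|\le\ell$ on $B_R(z)\times(t-R^2,t]$ satisfies $|D^jv(z,t)|\le C_jR^{1-j}$ for $j\geq 1$. So, away from the lateral boundary, $|D^2v|\le C/\sqrt t$ and $|v(\cdot,t)-v(\cdot,0)|\le C\sqrt t$.

**(F2)** Every $\ell$-Lipschitz function on $\mathbb R^n$ is the initial value of a solution on $\mathbb R^n\times[0,\infty)$ with $|Dv|\le\ell$. The solution is smooth for $t>0$, and up to $t=0$ wherever the data are smooth. Such solutions obey the comparison principle.

For (F2), one modifies the coefficients for $|Dv|>\ell$ to make the equation uniformly parabolic. The difference of two solutions solves a linear equation with drift $O(t^{-1/2})$, for which $(1+|z|^2)e^{C\sqrt t}$ is a supersolution on bounded time intervals. This gives comparison, and comparison with translates preserves the Lipschitz constant.

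Let $D_t=\partial_t-\varepsilon H\omega\,Dv\cdot D$ be the normal time derivative, $\Delta$ the Laplacian of $g$, and $dV=W\,dz$. The usual evolution equations are
$$(D_t-\Delta)h^j_i=\varepsilon|h|^2h^j_i,\qquad (D_t-\Delta)\omega=\varepsilon|h|^2\omega,\qquad D_t\,dV=-\varepsilon H^2dV.\tag{2.7}$$
The reaction terms cancel in the quotient
$$A:=h/\omega,$$
which is the Hessian of the graphing function viewed as an endomorphism through $g$. Define
$$P=D_t-\Delta-2\langle\nabla\log\omega,\nabla\,\cdot\,\rangle=\partial_t-g^{ij}\partial_{ij}-2g^{ij}(\log\omega)_i\partial_j .$$
Then $P\Phi(A)=-\sum_l\Phi''(\nabla_lA,\nabla_lA)$ for smooth orthogonally invariant $\Phi$. Hence
$$P\Phi(A)\ge0\quad\text{for every concave invariant }\Phi.\tag{2.8}$$
If $\Phi$ is not smooth, mollifying it shows that $\Phi(A)$ is a locally uniform limit of classical supersolutions. Comparison with smooth barriers, the Krylov–Safonov weak Harnack inequality [Li, Ch. VII] and the strong minimum principle therefore apply to it.

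## 3. Blow-up limits

The first lemma is a two-point argument in the manner of Ishii–Lions [IL]. See [LMZ] for a related argument for Hessian equations.

**Lemma 3.1.** *There is $K=K(n,k,\ell)$ with the following property. Let $u\in C^2(\overline B_1)$ be admissible, with $|Du|\le\ell$, $\sigma_k(\kappa[u])\le\delta^k$ and $|u-p\cdot x|\le\delta$, where $|p|\le\ell$ and $\delta\le1/K$. Then $|Du(0)-p|\le K\delta$.*

*Proof.* Let $w=u-p\cdot x$ and $a=K\delta\le1$, with $K\ge32$. Suppose $|Dw(0)|>a$. Then
$$w(x)-w(y)-a\big(s-\tfrac12s^2\big)-8\delta|x|^2,\qquad s=|x-y|,$$
has a positive maximum on $\{|x|\le\frac12,\ s\le\frac12\}$. At the maximum, $|x|<\frac12$, $0<s<\frac12$ and $8\delta|x|^2\le2\ell s$. So
$$|Du(x)-Du(y)|^2=|16\delta x|^2\le C\delta s.$$
Let $e=(x-y)/s$. The second-order condition gives, for all $\xi,\zeta$,
$$D^2u(x)(\xi,\xi)-D^2u(y)(\zeta,\zeta)\le-a\big((\xi-\zeta)\cdot e\big)^2+\frac as\big|(\xi-\zeta)^\perp\big|^2+16\delta|\xi|^2,\tag{3.1}$$
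where $\perp$ is the component orthogonal to $e$.

Put $\hat e=e/|e|_{g_x}$ and $T\xi=g_y^{-1/2}g_x^{1/2}\big(\xi-2g_x(\xi,\hat e)\hat e\big)$. Then $T$ is an isometry from $g_x$ to $g_y$, and
$$\xi-T\xi=2g_x(\xi,\hat e)\hat e+O(\sqrt{\delta s}\,|\xi|).$$
In a $g_x$-orthonormal basis, let $M=D^2u(x)$ and $M'=T^*D^2u(y)$. Apply (3.1) first with $(\xi,\zeta)=(\hat e,0)$ and then with $\zeta=T\xi$. This gives
$$M(\hat e,\hat e)\le-ca,\qquad M'\ge M+ca\,\hat e\otimes\hat e-C\delta I .$$
By Lemma 2.1(a), $M'-(cK/n-C)\delta I\in\Gamma_k$. For large $K$ this contradicts $\sigma_k(M')\le C\delta^k$. $\square$

A *blow-up sequence* consists of numbers $r_i\to0$ and smooth admissible solutions $v_i$ of (2.6) on $B_{R_i}\times[0,R_i]$, where $R_i\to\infty$, such that
$$|Dv_i|\le\ell,\qquad v_i(0,0)=0,\qquad \sigma_k(\kappa[v_i])\ge c\,r_i^k,\qquad \sigma_k(\kappa[v_i])\big|_{t=0}\le Cr_i^k.$$
By (F1), a subsequence converges locally uniformly, and smoothly for $t>0$, to a solution $v$ on $\mathbb R^n\times[0,\infty)$ with $\kappa[v]\in\overline\Gamma_k$. In particular $v_t\ge0$.

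**Proposition 3.2.**

(a) *If $v$ is independent of $t$, then $Dv_i(\cdot,0)$ converges locally uniformly to a constant.*

(b) *If $\sigma_k(\kappa[v_i])(0,1)\le Cr_i^k$ and $v(0,1)>0$, then $v(0,4)>2v(0,1)$.*

*Proof.* (a) We have $|h|\le H=0$, so $v$ is linear. Apply Lemma 3.1 on unit balls.

(b) Suppose that $v(0,4)\le2v(0,1)$, and let $U=v(\cdot,0)$.

**Step 1: $v(\cdot,t)$ is convex for $0\le t\le1$.** This is a strong maximum principle argument of the kind used by Huisken–Sinestrari [HS]. The supersolution $\mu_k(A)\ge0$ vanishes at $(0,1)$, and hence for all $0<t\le1$. There $\sigma_k(h)\equiv0$, so (2.7) gives
$$\sum_iF^{ii}h_{iil}=0,\qquad \sum_l\sigma_k''(\nabla_lh,\nabla_lh)=0.\tag{3.2}$$

Fix $t$ and consider the open set $\mathcal O=\{\kappa_n<0\}$. By Lemma 2.1(b), the quantities $F^{ii}$, $\sigma_{k-1}$ and $\sigma_{k-2}(\kappa|ij)$ are positive on $\mathcal O$. Concavity of $\sigma_k/\sigma_{k-1}$ and the first identity in (3.2) give
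$$\sum_{i\ne j}\sigma_{k-2}(\kappa|ij)h_{iil}h_{jjl}\le0 .$$
By (2.1) and the second identity, $h_{ijl}=0$ whenever $i\ne j$. By symmetry only the components $h_{lll}$ remain, and these vanish by the first identity. Thus $\nabla h=0$ on $\mathcal O$.

Suppose $\mathcal O\neq\emptyset$. If $\varepsilon\ne0$, this contradicts (2.2), since $\kappa_1>0>\kappa_n$. If $\varepsilon=0$, then $D^2v$ is constant on each component of $\mathcal O$. So $\mathcal O=\mathbb R^n$, contradicting $|Dv|\le\ell$.

**Step 2: $U$ is a cone.** Since $U$ is convex and $U(0)=0$, we have $\frac12U(2z)\ge U(z)$. By comparison, $\frac12v(2z,4t)\ge v(z,t)$. Our assumption forces equality at $(0,1)$, and hence for all $t\le1$. So $U(2z)=2U(z)$, and by convexity $U$ is positively homogeneous of degree one.

Thus $U$ is the support function of a compact convex set. Let $p_0$ be a relative interior point of this set, $Y$ the linear space parallel to its affine hull, $\pi$ the orthogonal projection onto $Y$, and $m=\dim Y$. Since $v(0,1)>0$, $U$ is not linear, so $m\ge1$. By uniqueness, $v-p_0\cdot z$ depends only on $(\pi z,t)$. Also
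$$v-p_0\cdot z\ge U-p_0\cdot z\ge\gamma|\pi z|\quad\text{for some }\gamma>0.$$

For large $R$, the function $v(z,1)-p_0\cdot z-|z|^2/R^2$ therefore has an interior minimum in $Y\cap B_R$. At that point $D^2v$ has rank $m$, so $\mu_m(A)>0$. The strong minimum principle gives $\mu_m(A)(0,1)>0$. As $A(0,1)\ge0$ and $\sigma_k(A)(0,1)=0$, we conclude that
$$\sigma_m(A)(0,1)>0,\qquad 1\le m<k.\tag{3.3}$$

**Step 3: $\sigma_m(A)(\cdot,t)\to0$ in measure on $B_1$ as $t\to0$.** By homogeneity, $D^2U(z,z)=0$ in distributions. So the nonnegative functions $D^2v(\cdot,t)(z,z)$ tend to $0$ in $L^1(B_1)$. The smallest eigenvalue of $D^2v|_Y$ is at most $D^2v(z,z)/|\pi z|^2$, so it tends to $0$ in measure. The other eigenvalues are bounded in $L^1(B_1)$, because $v(\cdot,t)$ is convex and $\ell$-Lipschitz. The claim follows from $\sigma_m(A)\le C\det(D^2v|_Y)$.

**Step 4: contradiction.** Let $A_i$ be the tensor $A$ of $v_i$, let $N$ be a large number, and set
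$$q_i=\Big(\frac{\sigma_k(A_i)}{r_i^k\,\sigma_m(A_i)}\Big)^{1/(k-m)},\qquad w_i=\frac{q_i}{N+q_i}\in(0,1).$$
By (2.8), $Pw_i\ge0$. By (3.3) and the hypothesis, there is $C_1$ independent of $N$ such that
$$w_i(0,1)\le C_1/N\quad\text{for large }i.\tag{3.4}$$

Fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. By (2.7), $(D_t-\Delta)(\omega w_i)\ge\varepsilon|h|^2\omega w_i$ along $v_i$. Since $\omega\,dV=dz$ and $|h|\le H$,
$$\frac d{dt}\int w_i\chi\,dz\ge\int w_i\big(\Delta\chi+D_t\chi+\varepsilon(|h|^2-H^2)\chi\big)dz\ge-C_2\int_{B_2}(1+|\varepsilon|H^2)\,dz.\tag{3.5}$$

For the limit $v$, the integral $\int_0^1\!\int_{B_2}|\varepsilon|H^2$ is finite. Indeed, for $\varepsilon\neq0$ and a cutoff $\zeta(z)$, equation (2.7) and $|D_t\zeta|\le CH$ give
$$\varepsilon\frac d{dt}\int\zeta^2dV\le C-\frac12\int H^2\zeta^2dV,$$
while $\int\zeta^2dV$ is bounded. We can therefore fix $\tau_0\in(0,\frac12)$, independently of $N$, so that for $v$
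$$C_2\int_0^{\tau_0}\!\!\int_{B_2}(1+|\varepsilon|H^2)\,dz\,dt<\tfrac18|B_1|.$$

The lower bound on $\sigma_k$ gives $q_i\ge c\,\sigma_m(A_i)^{-1/(k-m)}$. By Step 3 and smooth convergence at positive times, there is $\tau=\tau(N)\in(0,\tau_0/2)$ such that, for large $i$, $w_i(\cdot,\tau)\ge\frac12$ on three quarters of $B_1$. Integrate (3.5) from $\tau$, using smooth convergence on $[\tau,\tau_0]$. For large $i$ we get
$$\int_{B_2}w_i(\cdot,t)\,dz\ge\tfrac38|B_1|-\tfrac18|B_1|=\tfrac14|B_1|\qquad(\tau_0/2\le t\le\tau_0).$$
The coefficients of $P$ are bounded uniformly in $i$ on $B_4\times[\tau_0/4,2]$. The weak Harnack inequality yields $w_i(0,1)\ge c(\tau_0)>0$, with $c(\tau_0)$ independent of $N$. For large $N$ this contradicts (3.4). $\square$

## 4. Proof of Theorem 4

Let $\Sigma_t$ be the mean curvature flow of a hypersurface $\Sigma$ in the given class. By (2.7) and concavity, $(D_t-\Delta)\sigma_k^{1/k}\ge0$. So $\Sigma_t$ remains admissible with $\sigma_k\ge1/\Lambda$, and it moves inward. The support function $s=X\cdot\nu$ satisfies
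$$(D_t-\Delta)s=|h|^2s-2H\ge-n/s.$$
Hence $s\ge1/(2\Lambda)$ for $t\le t_0=1/(4n\Lambda^2)$, as long as the flow exists. Write $\Sigma_t=\{\varrho(e,t)e:e\in S^n\}$.

For $|z|\le1/(4\Lambda)$ we have $(X-z)\cdot\nu\ge1/(4\Lambda)$. If also $z\perp e$, the ray from $z$ in direction $e$ meets $\Sigma_t$ exactly once, at a point $z-v^e(z,t)e$ where $e\cdot\nu\ge1/(4\Lambda^2)$. Thus $v^e$ solves (2.6) with $\varepsilon=1$ and $|Dv^e|\le4\Lambda^2$. By (F1), $|h|\le C/\sqrt t$, so the flow exists up to $t_0$.

Any choice of hypersurfaces $\Sigma_i$ in the class, directions $e_i$ and scales $r_i\to0$ now gives a blow-up sequence
$$v_i(z,t)=r_i^{-1}\big(v^{e_i}(r_iz,r_i^2t)-v^{e_i}(0,0)\big).$$
Define
$$J(\Sigma,r)=\frac1r\max_e\Big(\frac{\varrho(e,0)}{\varrho(e,r^2)}-1\Big),\qquad J^*=\limsup_{r\to0}\ \sup_\Sigma J(\Sigma,r).$$
By (F1), $J^*<\infty$. We claim that $J^*=0$.

Otherwise choose $\Sigma_i$ and $r_i\to0$ with $J(\Sigma_i,r_i)\to J^*>0$, and let $e_i$ attain the maximum. Dilate the flow of $\Sigma_i$ at time $r_i^2$ by the factor $1+r_iJ(\Sigma_i,r_i)$. The result encloses $\Sigma_i$ and touches it in the direction $e_i$. Comparing second fundamental forms there gives
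$$\sigma_k(\kappa[v_i])(0,1)\le Cr_i^k .$$
Moreover
$$v_i(0,1)=\varrho_i(e_i,r_i^2)\,J(\Sigma_i,r_i),\qquad v_i(0,4)\le2\varrho_i(e_i,4r_i^2)\,J(\Sigma_i,2r_i).$$
Along a subsequence the two radii have the same positive limit. Hence $v(0,1)>0$ and $v(0,4)\le2v(0,1)$. This contradicts Proposition 3.2(b).

So $J^*=0$. For fixed $t$, the hypersurface $\Sigma_{r^2t}$ then lies within $o(r)$ of $\Sigma$, uniformly in the class. Every blow-up limit is therefore independent of $t$.

If the theorem failed, there would be points $X_i,X_i'\in\Sigma_i$ with $r_i=|X_i-X_i'|\to0$ and $|\nu(X_i)-\nu(X_i')|\ge c$. Blowing up with $e_i=X_i/|X_i|$ contradicts Proposition 3.2(a). $\square$

## 5. Graphs: boundary estimates and continuity of the gradient

In this section $u$ is as in Theorem 3. Extend $\varphi$ smoothly to $\overline\Omega$. Let $\rho$ be a smooth defining function of $\Omega$, negative inside, with $D^2\rho\ge2I$. The next proof uses Ivochkina's device of adding the squares of tangential derivatives [Iv].

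**Lemma 5.1.** *If $y=a(x)\cdot Du+a_0(x)$ satisfies $y\le0$ on $\partial\Omega$, then $y\le C(\|a\|_{C^2}+\|a_0\|_{C^2})|\rho|$ in $\Omega$.*

*Proof.* Normalize the sum of the norms to $1$. It suffices to work in a collar of $\partial\Omega$ where $|D\rho|\ge c$.

By (2.4), $\nabla_iy=\kappa_i\,a\cdot E_i+O(1)$. Differentiating the equation gives $\sum_iF^{ii}h_{iil}=\kappa_l\,f_p\cdot E_l+O(1)$. So (2.4) and (2.5) yield
$$Ly=\sum_id_i\nabla_iy+O\Big(\mathcal F+\sum F^{ii}|\kappa_i|\Big),\qquad d_i=f_p\cdot E_i-2F^{ii}\nabla_i\log\omega .\tag{5.1}$$
The $d_i$ do not depend on $y$, and $|d_i|\le C(1+F^{ii}|\kappa_i|)$ by (2.3).

Formula (5.1) also applies to the functions $T_{jl}=(\rho_j\partial_l-\rho_l\partial_j)(u-\varphi)$, which vanish on $\partial\Omega$. They satisfy
$$\sum_{j<l}(\nabla_iT_{jl})^2\ge\tfrac12\kappa_i^2|E_i\wedge D\rho|^2-C.$$
The $E_i$ form a uniformly independent basis. So at each point $|E_i\wedge D\rho|\ge c$ for all $i$ except at most one index $r$. For $\tilde y=y+\sum_{j<l}T_{jl}^2$, Lemma 2.1(c) and the Cauchy–Schwarz inequality give
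$$\begin{aligned}L\tilde y&\ge cQ_r-C\Big(\mathcal F+|\nabla\tilde y|+\sum F^{ii}|\kappa_i|(1+|\nabla_i\tilde y|)\Big)\\&\ge-C\Big(\mathcal F+|\nabla\tilde y|+\sum F^{ii}(\nabla_i\tilde y)^2\Big).\end{aligned}$$
Thus, for a large fixed $\gamma$, the bounded function $Z=e^{\gamma\tilde y}-1$ satisfies $LZ\ge-C_1(\mathcal F+|\nabla Z|)$. Also $Z\le0$ on $\partial\Omega$.

On the collar $\{-1/(4N)<\rho<0\}$, put $b=\rho+N\rho^2$. Then $|Db|\le|D\rho|$ and $D^2b\ge I+2N\,D\rho\otimes D\rho$. By (2.5) and Gårding's inequality, for large fixed $N$,
$$Lb\ge c\mathcal F+cN^{1/k}-C\ge c\mathcal F+C_1|\nabla b|.$$
For large $K$ we have $Z+Kb\le0$ on the boundary of this collar. At an interior maximum, $|\nabla Z|=K|\nabla b|$, so $L(Z+Kb)\ge(cK-C_1)\mathcal F>0$, which is impossible. Hence $\gamma y\le Z\le K|\rho|$. $\square$

**Proposition 5.2.** *We have $|D^2u|\le C$ on $\partial\Omega$, and*
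$$|Du(x)-Du(x_0)|\le C|x-x_0|^{1/2}\qquad(x\in\overline\Omega,\ x_0\in\partial\Omega).\tag{5.2}$$

*Proof.* Lemma 5.1 applied to $\pm T_{jl}$ gives $|D^2u(\tau,\cdot)|\le C$ on $\partial\Omega$ for unit tangent vectors $\tau$. So $Du$ is Lipschitz along $\partial\Omega$. Apply the lemma to
$$y=\pm(u_l-u_l(x_0))-C(s+|x-x_0|^2/s)$$
for each constant $s\in(0,1]$. Then choose $s=|x-x_0|^{1/2}$ to obtain (5.2).

For the double normal derivative we follow Trudinger's idea [Tr]. Let $q=a\cdot D(u-\varphi)$, where $a$ is smooth and equals $D\rho/|D\rho|^2$ near $\partial\Omega$. On $T\partial\Omega$, the metric $g$ is determined by $\varphi$, and the compression of $A=Wh$ is
$$A'=(D^2\varphi+qD^2\rho)\big|_{T\partial\Omega}\in\Gamma_{k-1}.$$
Let $\mu_{k-1}(A')$ attain its minimum $m_0>0$ at $x_0\in\partial\Omega$. Use a smooth $g$-orthonormal frame of $T\partial\Omega$ near $x_0$. Choose a constant trace-one matrix $\Theta$ in the dual cone with $\operatorname{tr}(\Theta A'(x_0))=m_0$. On $\partial\Omega$ near $x_0$,
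$$\operatorname{tr}(\Theta D^2\varphi)+q\operatorname{tr}(\Theta D^2\rho)\ge m_0,$$
with equality at $x_0$. Here $\operatorname{tr}(\Theta D^2\rho)\ge c$, and $q$ and $m_0$ are bounded.

Solve this inequality for $q$, cut off the resulting lower bound, and subtract $C|x-x_0|^2$. We obtain a function $\alpha$ with $\|\alpha\|_{C^2(\overline\Omega)}\le C$ such that $\alpha\le q$ on $\partial\Omega$, with equality at $x_0$. Lemma 5.1 for $y=\alpha-q$ bounds the double normal derivative of $u$ at $x_0$ from above. Since $H>0$, we get $|D^2u(x_0)|\le C$.

So $A(x_0)$ lies in a fixed compact subset of $\Gamma_k$, and therefore $m_0\ge c$. Hence $\sigma_{k-1}(A')\ge c$ on all of $\partial\Omega$. Let $\mathbf n$ be the $g$-unit normal to $T\partial\Omega$. The expansion $\sigma_k(A)=A(\mathbf n,\mathbf n)\sigma_{k-1}(A')+O(1)$ now bounds $A(\mathbf n,\mathbf n)$. $\square$

**Proposition 5.3.** *Consider a family of admissible functions $u\in C^\infty(\overline\Omega)$ satisfying $|Du|\le\ell$, $c\le\sigma_k(\kappa[u])\le C$ and (5.2), with uniform constants. Then the gradients $Du$ are equicontinuous on $\overline\Omega$.*

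*Proof.* Extend $u$ to an $\ell$-Lipschitz function on $\mathbb R^n$, and let $v$ be its flow. Put $\Omega_\delta=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)\ge\delta\}$, for small $\delta>0$.

*The flow stays admissible in the interior.* Fix $c_0>0$ so that, in $\Omega$ at $t=0$, the tensor $A$ lies in the closed convex set $\mathcal K=\{M\in\Gamma_k:\sigma_k(M)\ge c_0\}$. By (2.8) and (F1), $y=\operatorname{dist}(A,\mathcal K)$ satisfies $Py\le0$, and $y\le C/\sqrt t$ for $t\le1$. Also $y\to0$ locally uniformly in $\Omega$ as $t\to0$.

For $x\in\Omega_\delta$, put $\chi(z)=\delta^2/4-|z-x|^2$ and $b=C't^k\chi^{-2k-1}$. In the region $\{\chi>K\sqrt t\}$, with $K$ large,
$$Pb\ge b\Big(\frac kt-\frac C{\chi^2}-\frac C{\chi\sqrt t}\Big)>0 .$$
For large $C'$ we have $b\ge y$ where $\chi=K\sqrt t$. So $y(x,t)\le C_\delta t^k$ for small $t$.

Along the segment from $A$ to its nearest point in $\mathcal K$, the value of $\sigma_k$ therefore varies by at most $C_\delta t^{k-(k-1)/2}$. Hence there is $t_\delta>0$ such that $A\in\Gamma_k$ and $\sigma_k(A)\ge c_0/2$ on $\Omega_\delta\times[0,t_\delta]$. Consequently, rescaling about points of $\Omega_\delta$ at scales $r_i\to0$ produces blow-up sequences.

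*The displacement is $o(r)$.* Define
$$J^*(\delta)=\limsup_{r\to0}\ \sup_u\ \max_{\Omega_\delta}\frac{v(\cdot,r^2)-u}r<\infty .$$
Let $x\in\partial\Omega_\delta$, and let $p$ be the value of $Du$ at a nearest point of $\partial\Omega$. By (5.2), for all $z\in\mathbb R^n$,
$$u(z)-u(x)-p\cdot(z-x)\le C\sqrt\delta\,|z-x|+\frac{2\ell}\delta|z-x|^2\le C\sqrt\delta\,r+a|z-x|^2,$$
where $a=C\sqrt\delta/r+2\ell/\delta$. Adding $Cat$ to this quadratic gives a supersolution of $\partial_t-g^{ij}(Dv)\partial_{ij}$. Thus
$$v(x,r^2)-u(x)\le C_3\sqrt\delta\,r+Cr^2/\delta\qquad\text{on }\partial\Omega_\delta,$$
with $C_3$ independent of $\delta$.

Suppose $J^*(\delta)>C_3\sqrt\delta$. Along a sequence realizing $J^*(\delta)$, the maximum is attained at interior points $x_i$ of $\Omega_\delta$. There $Dv(\cdot,r_i^2)=Du$ and $D^2v(\cdot,r_i^2)\le D^2u$, so $\sigma_k(\kappa[v])(x_i,r_i^2)\le C$. The blow-up limit $v_\infty$ about $x_i$ satisfies
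$$v_\infty(0,1)=J^*(\delta)>0,\qquad v_\infty(0,4)\le2J^*(\delta).$$
This contradicts Proposition 3.2(b). So $J^*(\delta)\le C_3\sqrt\delta$ for all small $\delta$. Since $J^*$ is nonincreasing in $\delta$, it vanishes identically.

All blow-up limits about points of $\Omega_\delta$ are therefore independent of $t$. As in Section 4, Proposition 3.2(a) gives equicontinuity on each $\Omega_\delta$. Together with (5.2), this proves the proposition. $\square$

## 6. Proof of Theorems 2 and 3

In Theorem 2, let $G=\nu$, $E_i=e_i$ and $b=|X|^2$. In Theorem 3, let $G=Du$ and $b=|x|^2$. In both cases $\sigma_k=f(X,G)$, $c\le|E_i|\le C$, and
$$\nabla_iG=\kappa_iE_i,\qquad\nabla_{ii}G=\sum_lh_{iil}E_l+O(\kappa_i^2),\qquad Lb\ge c\mathcal F-C.$$

By Theorem 4 or Proposition 5.3, $G$ has a uniform modulus of continuity. Given $a\ge1$, a partition of unity therefore yields a smooth map $Z$ on $\mathbb R^{n+1}$ with $\|Z\|_{C^2}\le C(a)$ and $|G-Z|\le1/a$ on the hypersurface. Consider
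$$\log\kappa_1+a|G-Z|^2+a'b .$$
This is the usual type of test function (compare [CW] and [Q, Section 5]), with $G-Z$ in place of the gradient. Below, $c$ and $C$ are independent of $a$ and $a'$, while $C_*$ may depend on them.

It suffices to bound $\kappa_1$ at a maximum point. By Proposition 5.2 we may assume that the point is interior and that $\kappa_1\ge1$. Then $|\nabla f|\le C\kappa_1\le CQ$, so $|LG|\le CQ$, and
$$L\big(a|G-Z|^2+a'b\big)\ge(ca-C)Q+(ca'-C(a))\mathcal F-C_*.\tag{6.1}$$

Extend $e_1$ by radial parallel transport, and replace $\kappa_1$ by $h(e_1,e_1)$ in the test function. The first-order condition and $a|G-Z|\le1$ give
$$|h_{11i}|/\kappa_1\le C|\kappa_i|+C_*.\tag{6.2}$$
Hence $\nabla_{11}f\ge-C\kappa_1^2-C_*\kappa_1$. Differentiate the equation twice. Using (2.1) and the concavity of $\log\sigma_k$,
$$\sum F^{ii}h_{ii11}\ge\nabla_{11}f-\frac{(\nabla_1f)^2}f+2\sum_{i>1}\sigma_{k-2}(\kappa|1i)h_{11i}^2 .$$
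With (2.2), this yields
$$L\log h_{11}\ge-CQ-C_*+\frac2{\kappa_1}\sum_{i>1}\sigma_{k-2}(\kappa|1i)h_{11i}^2-\sum_iF^{ii}\frac{h_{11i}^2}{\kappa_1^2}.\tag{6.3}$$

We estimate the last sum term by term.

- Suppose $|\kappa_i|\le\kappa_1/3$ and $F^{ii}\ge3F^{11}$. By (2.1), $\sigma_{k-2}(\kappa|1i)\ge F^{ii}/(2\kappa_1)$. So the $i$-th term is absorbed by the preceding sum.
- Otherwise $F^{ii}\le9Q/\kappa_1^2$. By (6.2), the $i$-th term is at most $(C+C_*\kappa_1^{-2})Q$.

Adding (6.1) and (6.3), we find
$$0\ge\big(ca-C-C_*\kappa_1^{-2}\big)Q+\big(ca'-C(a)\big)\mathcal F-C_* .$$
Fix $a$ with $ca-C\ge2$, and then $a'$ with $ca'\ge C(a)$. Either $\kappa_1^2\le C_*$, or $c\kappa_1\le Q\le C_*$. Since $|\kappa|\le H\le n\kappa_1$, both theorems follow. $\square$

## 7. Proof of Theorem 1

Necessity is clear. Let $\varepsilon=-1$, and let $\varphi$ also denote a spacelike admissible extension of the data. We first show that $\varphi$ can replace a subsolution in the gradient estimate.

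**Lemma 7.1.** *Every spacelike admissible solution $u\in C^\infty(\overline\Omega)$ satisfies $|Du|\le\ell<1$. Here $\ell$ depends only on $n,k,\Omega,\varphi$, and on $\inf\psi$ and $\|\psi\|_{C^1}$ over $|z|\le\max|\varphi|+\operatorname{diam}\Omega$.*

*Proof.* Let $\beta(s)=s-\eta(e^{Ns}-1)$ for $0\le s\le\operatorname{diam}\Omega$. We choose $N$ large and then $\eta>0$ small, so that in particular $\max|D\varphi|<\beta'<1$. We claim that
$$|u(x)-\varphi(y)|\le\beta(|x-y|)\qquad(x\in\overline\Omega,\ y\in\partial\Omega).\tag{7.1}$$
This holds for $x\in\partial\Omega$, since $\Omega$ is convex.

Suppose $\varphi(y)-u(x)-\beta(|x-y|)$ has a positive maximum, so that $x\in\Omega$. Let $e=(x-y)/|x-y|$ and $T=T_y\partial\Omega$. Convexity gives $e\cdot D\rho(y)<0$. The first-order conditions are
$$Du(x)=-\beta'e=D\varphi(y)+qD\rho(y)$$
for some $q$ with $|q|\le C$. Since $Du(x)\cdot D\rho(y)>0$ and $|Du(x)|>|D\varphi(y)|$, we have $q>0$.

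At $x$, $W^2=1-\beta'^2$ tends to $0$ with $\eta$, and $-\beta''=N(1-\beta')\ge NW^2/2$. Move $y$ along $\partial\Omega$ with velocity $\tau\in T$, and move $x$ with velocity $\tau+te$. The second-order condition gives
$$D^2u(\tau+te,\tau+te)\ge(D^2\varphi+qD^2\rho)(\tau,\tau)+\tfrac12NW^2t^2.\tag{7.2}$$

On $T$, the metric $g$ of $u$ at $x$ equals the metric of $\varphi$ at $y$, so it is uniformly positive there. Also $g(e,\xi)=W^2\,e\cdot\xi$ for all $\xi$. Hence $|e|_g=W$, and the $g$-projection of $e$ to $T$ is $O(W^2)$. The $g$-unit normal to $T$ therefore has the form $\tau_0+t_0e$ with $|\tau_0|\le CW$ and $t_0\ge1/W$. In an adapted $g$-orthonormal basis, (7.2) implies
$$A(x)\ge\operatorname{diag}\big(D^2\varphi|_T,\ N/2\big)-CW\,I .$$

Since $\varphi$ is admissible, $D^2\varphi|_T$ lies in a fixed compact subset of $\Gamma_{k-1}$. For large $N$, the block matrix lies in a compact subset of $\Gamma_k$. For small $\eta$ we get $\sigma_k(A)\ge c$. Then $\psi=W^{-k}\sigma_k(A)\ge cW^{-k}$, which is false for small $\eta$.

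At a positive maximum of $u(x)-\varphi(y)-\beta(|x-y|)$, the same computation with reversed inequalities and $|q|\le C$ gives $\operatorname{tr}A\le C-N/2$. This contradicts admissibility for large $N$. So (7.1) holds, and it gives $|Du|\le\beta'(0)=1-\eta N$ on $\partial\Omega$.

For the interior (compare [Ba, GJ]), we have $|\nabla u|^2=\omega^2-1$, $|\nabla\psi|\le C\omega$ and $Lu=k\psi\omega$. By (2.3),
$$L\log\omega=\frac{\langle\nabla\psi,\nabla u\rangle}\omega+Q-\sum F^{ii}\kappa_i^2\frac{(\nabla_iu)^2}{\omega^2}\ge-C\omega .$$
So $L(\log\omega+Ku)>0$ for large $K$, and this function attains its maximum on $\partial\Omega$. This bounds $\omega$. $\square$

We now apply the continuity method to
$$\sigma_k(\kappa[u])=\theta\,\psi(x,u)+(1-\theta)\,\sigma_k(\kappa[\varphi])(x),\qquad u=\varphi\ \text{ on }\partial\Omega,\qquad 0\le\theta\le1 .$$
At $\theta=0$, the function $\varphi$ is a solution. The set of solvable $\theta$ is open, because $\psi_z\ge0$ makes the linearized operator invertible.

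Lemma 7.1 and Theorem 3 give $|Du|\le\ell<1$ and $|D^2u|\le C$, uniformly in $\theta$. So the equation, written for $\sigma_k^{1/k}$, is uniformly elliptic and concave in $D^2u$. The global Evans–Krylov and Schauder estimates [GT, Ch. 17] bound all higher derivatives. The set of solvable $\theta$ is therefore closed, and it contains $\theta=1$.

For uniqueness, suppose the difference of two solutions has a positive maximum. At a maximum point their gradients agree. By convexity of $\Gamma_k$, all their convex combinations are admissible near that point. The difference then solves a linear elliptic equation there, with nonpositive zeroth-order coefficient. By the strong maximum principle, the set of maximum points is open and closed. This contradicts the boundary condition. $\square$
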